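\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\newtheorem*{theoremd}{Theorem D}
\theoremstyle{definition}
\newtheorem{defi}{Definition}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Rot}{Rot}

\begin{document}

\title[Simple length spectra and cone surfaces]{On the simple length spectral characterization of hyperbolic cone surfaces and Bowditch's question}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider representations of a punctured surface group into $\mathrm{PSL}(2,\R)$ with elliptic or parabolic peripheral holonomy. If the translation lengths of the non-peripheral simple closed curves are bounded away from zero, we prove that the representation is the holonomy of a hyperbolic cone surface with angles less than $2\pi$, with one explicit exception on once-punctured surfaces. We then show, for every genus and all peripheral angles, that almost every non-extremal representation sends some non-peripheral simple closed curve to an elliptic element. Thus Bowditch's question for punctured surfaces has a positive answer almost everywhere outside the extremal components, where the known counterexamples lie. The main tool is a maximum principle for the motion of a branch point.
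\vskip 10pt
\noindent Keywords: hyperbolic cone surfaces; simple length spectrum; Bowditch's question; branched hyperbolic structures.\\
\noindent Mathematics Subject Classification (2020): 57K20, 57M50, 30F60, 58E20.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $S=S_{g,n}$ is an oriented surface of genus $g$ with $n\ge1$ punctures, where $\chi(S)<0$ and $(g,n)\ne(0,3)$. Put $G=\mathrm{PSL}(2,\R)$. We study representations $\rho:\pi_1S\to G$ which send the counterclockwise loop $c_i$ about each puncture to an elliptic or parabolic element. The \emph{angle} at that puncture is $\theta_i=\theta(\rho(c_i))$, where
\[
\theta(A)=\begin{cases}
\phi,&\text{if $A$ is a counterclockwise rotation by }\phi\in(0,2\pi),\\
0,&\text{if $A$ is conjugate to $z\mapsto z+1$ (\emph{positive} parabolic)},\\
2\pi,&\text{if $A$ is conjugate to $z\mapsto z-1$ (\emph{negative} parabolic)},\\
0,&\text{if $A$ is hyperbolic}.
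\end{cases}
\]
A \emph{curve} always means a simple closed curve which is neither null-homotopic nor peripheral. We write $\ell_\rho(\alpha)$ for the translation length of $\rho(\alpha)$ on the hyperbolic plane $\HH$. The \emph{mirror image} $\bar\rho$ is the conjugate of $\rho$ by a reflection.

\subsection{Characterization of hyperbolic cone surfaces}
Pan \cite{Pa} proved, for all but a few small surfaces, that a hyperbolic cone surface with angles less than $\pi$ is determined by the lengths of its curves, and that these lengths are comparable to those of a surface with cusps. In particular they are bounded away from zero (see also \cite{TWZ,Na}). The holonomy of a cone surface is usually dense in $G$, so discreteness cannot distinguish it from other representations. Our first result is that the simple length spectrum does.

\begin{theorema}
Suppose that $\inf_\alpha\ell_\rho(\alpha)>0$, where $\alpha$ runs over all curves. Then, after replacing $\rho$ by $\bar\rho$ if necessary, one of the following holds.
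\begin{enumerate}[(a)]
\item $\rho$ is the holonomy of a hyperbolic cone surface whose cone points and cusps are the punctures, with angles $\theta_i\in[0,2\pi)$.
\item $n=1$, $g\ge2$, $\theta_1=2\pi$, and the mapping class group orbit of $\rho$ accumulates on the holonomy of a closed hyperbolic surface of genus $g$.
\end{enumerate}
\end{theorema}

The hypothesis on the peripheral holonomy is needed. Every Schottky representation has lengths bounded below, whatever the topological type of its quotient.

\subsection{Bowditch's question}
Call $\rho$ \emph{totally hyperbolic} if it sends every curve to a hyperbolic element. Bowditch \cite[Question C]{Bo} asked whether a non-elementary totally hyperbolic representation with parabolic peripheral holonomy must be Fuchsian. Goldman \cite{Go1} described the one-holed torus for all boundary traces. Yang \cite{Ya} found counterexamples on $S_{0,4}$, and Ryu \cite{Ry} found them on general punctured surfaces. For closed surfaces there are positive answers by March\'e--Wolff \cite{MW} in genus two, by Lin \cite{Li} for Euler number zero, and by Wan \cite{Wa} almost everywhere for small non-zero Euler number.

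Let $\Vol(\rho)$ be the volume of $\rho$ (see \S\ref{sec:vol}). The \emph{defect} of $\rho$ is the integer
\begin{equation}\label{eq:defect}
k(\rho)=\frac1{2\pi}\Big(2\pi|\chi(S)|-\sum_i\theta_i-\Vol(\rho)\Big).
\end{equation}
We call $\rho$ \emph{extremal} if $k(\rho)=0$ or $k(\bar\rho)=0$. Cone surfaces with angles less than $2\pi$ are extremal. So are the examples of Yang and Ryu, whose angles are $(2\pi,0,\dots,0)$.

\begin{theoremb}
Suppose that $\rho$ is totally hyperbolic, and that no essential embedded pair of pants $P\subset S$ has image $\rho(\pi_1P)$ fixing a point of $\partial\HH$. Then, after replacing $\rho$ by $\bar\rho$ if necessary,
\[
k(\rho)=0\quad\text{and}\quad\Vol(\rho)\ge0 .
\]
If moreover none of the numbers $\theta_i$ and $\theta_i+\theta_j$ $(i\neq j)$ equals $2\pi$, then $\rho$ is the holonomy of a hyperbolic cone surface with angles $\theta_i$.
\end{theoremb}

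The condition on pairs of pants holds for every faithful representation, and for almost every representation. Totally hyperbolic representations with discrete image are covered by Theorem A, since the hyperbolic elements of a finitely generated Fuchsian group have lengths bounded below. We do not treat the remaining null set.

\subsection{The action of the mapping class group}
Fix the peripheral conjugacy classes. Let $\mathcal X$ be the manifold of conjugacy classes of absolutely irreducible representations with these peripheral classes, with its Lebesgue measure class. The volume and the defect are locally constant on $\mathcal X$.

\begin{theoremc}
\begin{enumerate}[(a)]
\item Almost every non-extremal point of $\mathcal X$ sends some curve to an elliptic element of infinite order. The pure mapping class group acts properly discontinuously on no non-empty invariant open set of non-extremal points.
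\item Suppose that no $\theta_i$ and no $\theta_i+\theta_j$ $(i\ne j)$ equals $2\pi$. Then almost every point of positive volume either has such a curve or is the holonomy of a hyperbolic cone surface with angles $\theta_i$.
\end{enumerate}
\end{theoremc}

For angles less than $\pi$, part (b) says that the Teichm\"uller spaces of cone surfaces in \cite{Pa} account for almost all totally hyperbolic representations of positive volume. For parabolic peripheral holonomy and $g\ge2$, Joshi and Ryu \cite{JR} reduce Goldman's ergodicity conjecture \cite{Go2} on the non-extremal components to Bowditch's question on those components. Part (a) answers that question outside a null set. Nothing below depends on \cite{JR}.

\subsection{Branched cone surfaces}
The proofs rest on the fact that a branch point can always be moved so as to degenerate the surface.

\begin{theoremd}
Let $\Sigma$ be a punctured surface with $\chi(\Sigma)<0$. Let $K\subset\mathrm{Hom}(\pi_1\Sigma,G)$ be closed and invariant under conjugation and pure mapping classes, with constant peripheral traces up to sign. Let $\mathcal B$ be the set of branched structures on $\Sigma$ with holonomy in $K$ and area at most $E$. If their Riemann surfaces lie in a compact subset of moduli space, then no member of $\mathcal B$ has a branch point or a cone angle greater than $2\pi$.
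\end{theoremd}

We move a branch point by the surgery of Tan \cite{Ta}, along two arcs on which an electrostatic potential takes equal values. This is modelled on Gabai's cut-and-paste along double arcs \cite{Ga} and on the exchange argument of Meeks--Yau \cite{MY}. Branched structures are obtained by minimizing energy, as in \cite{SU,SY}. For closed surfaces, Deroin--Tholozan \cite{DT2} split a minimizing sequence into holomorphic, antiholomorphic and constant pieces, and Lin \cite{Li} proves that totally hyperbolic representations admit branched developing maps.

Section \ref{sec:pre} collects facts about volume, branched structures and energy. Theorem D is proved in Section \ref{sec:max} and Theorem A in Section \ref{sec:A}. Section \ref{sec:short} studies the short curves of a totally hyperbolic representation. Theorems B and C are proved in Section \ref{sec:B}.

\section{Representations and hyperbolic cone metrics}\label{sec:pre}

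In this section $\Sigma$ is a connected oriented surface of finite type, with $\chi(\Sigma)<0$ and at least one end. We picture the ends as punctures and orient the peripheral loops $c_i$ counterclockwise. Mapping classes preserve the orientation and each end.

\subsection{Volume and defect}\label{sec:vol}
The group $\pi_1\Sigma$ is free, so the action of a representation $\sigma$ on $\partial\HH=\R/2\pi\mathbb Z$ lifts to an action $\tilde\sigma$ on $\R$. Let $\Rot$ denote the translation number, and set
\[
\Vol(\sigma)=-\sum_i\Rot\tilde\sigma(c_i).
\]
This does not depend on the lift. Up to normalization it is the Toledo invariant \cite{BIW,DT1}. If no $\sigma(c_i)$ is trivial, define $k(\sigma)$ as in \eqref{eq:defect}. The following properties are immediate from the formula.
\begin{itemize}
\item $\Vol$ is continuous, invariant under conjugation and mapping classes, and additive under cutting along curves.
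\item $\Vol(\bar\sigma)=-\Vol(\sigma)$, and $\Vol(\sigma)=0$ if $\sigma$ fixes a point of $\HH\cup\partial\HH$.
\item $k$ is an integer, and it is additive under cutting along curves with hyperbolic holonomy.
\item If exactly $p$ ends are non-hyperbolic, then
\begin{equation}\label{eq:kk}
k(\sigma)+k(\bar\sigma)=2|\chi(\Sigma)|-p .
\end{equation}
\end{itemize}

\subsection{Branched structures}
\begin{defi}
A \emph{branched structure} on $\Sigma$ with holonomy $\sigma$ consists of a complex structure $X$ of finite type on $\Sigma$ and a non-constant $\sigma$-equivariant holomorphic map $f:\widetilde X\to\HH$. Its \emph{branch points} are the critical points of $f$ in $X$.
\end{defi}

By the Schwarz lemma, no $\sigma(c_i)$ is hyperbolic. Identify $\widetilde X/\langle c_i\rangle$ with the punctured disc $0<|z_i|<1$. After composing $f$ with an isometry, the removable singularity theorem gives one of the forms
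\begin{equation}\label{eq:local}
f=z_i^{\beta_i}F_i(z_i)\ \text{ (disc model, $\beta_i>0$)},\qquad e^{2\pi\sqrt{-1}f}=z_iF_i(z_i)\ \text{ (cusp, $\beta_i=0$)}.
\end{equation}
Here $F_i$ is holomorphic on the unit disc, $F_i(0)\ne0$, and $|F_i|\le1$ by the maximum principle. The \emph{natural coordinate} is $\zeta_i=z_iF_i^{1/\beta_i}$ in the first case and $\zeta_i=z_iF_i$ in the second. Up to rotation it depends only on the germ of $f$ at the puncture, and
\begin{equation}\label{eq:schwarz}
m_i:=|d\zeta_i/dz_i|(0)\le1 .
\end{equation}
The same holds at any point of $X$, if $z_i$ is the coordinate on the disc $\widetilde X$ centred at that point.

The pulled-back metric has angle $2\pi\beta_i$ at the $i$-th puncture. Its area is
\begin{equation}\label{eq:GB}
2\pi\Big(|\chi(\Sigma)|-\sum\beta_i-\#\{\text{branch points, with multiplicity}\}\Big).
\end{equation}
If there is no branch point, this area equals $\Vol(\sigma)$. To see this, lift $\sigma$ by means of a nowhere zero vector field and apply the Poincar\'e--Hopf theorem. A \emph{cone surface} is a structure with no branch point and with all $\beta_i<1$. Its holonomy has defect zero.

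\begin{lemma}\label{lem:open}
Let $\sigma_j$ converge to the holonomy $\sigma$ of a cone surface. Assume that each $\sigma_j(c_i)$ is either conjugate to $\sigma(c_i)$ or hyperbolic. Then for large $j$, $\sigma_j$ is the holonomy of a cone surface with geodesic boundary at the hyperbolic ends.
\end{lemma}
\begin{proof}
Remove standard neighbourhoods of the ends, and deform the compact remainder by the Ehresmann--Thurston principle \cite{CEG}. At an end of the first kind, glue back a cone or a cusp. An end of the second kind was a cusp. There we glue in the annulus between the deformed horocycle and the axis.
\end{proof}

\subsection{Energy}
The energy of an equivariant $W^{1,2}_{\rm loc}$ map $u:\widetilde X\to\HH$ is $\frac12\int_X|du|^2$. It equals the area when $u$ is holomorphic or antiholomorphic. The next three lemmas follow the method of \cite{SU,SY}.

\begin{lemma}\label{lem:cpt}
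Let $X_j$ be complex structures of finite type on $\Sigma$. Let $u_j$ be $\sigma_j$-equivariant maps of energy at most $E+o(1)$, defined outside (possibly empty) cusp neighbourhoods whose Poincar\'e areas tend to $0$. After passing to a subsequence and changing the markings, there is a multicurve $\Delta$ such that:
\begin{enumerate}[(a)]
\item $\ell_{\sigma_j}(\delta)\to0$ for every $\delta\in\Delta$, and $\Delta$ is empty only if $X_j$ converges;
\item on each component $Y$ of $\Sigma\setminus\Delta$, conjugates of $\sigma_j$ converge to a representation $\sigma_Y$;
\item there are $\sigma_Y$-equivariant maps, for complex structures of finite type on the $Y$, of total energy at most $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $X_j$ converge in the Deligne--Mumford compactification, and let $\Delta$ be the pinched multicurve. By the Cauchy--Schwarz inequality, an annulus of modulus $M$ about $\delta$ carries energy at least $\frac12M\ell_{\sigma_j}(\delta)^2$. This gives (a).

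The Poincar\'e metrics converge on compact subsets of each $Y$. By the Poincar\'e inequality, we can compose $u_j$ with isometries so that its distance to a base point of $\HH$ is locally bounded in $L^2$ on $\widetilde Y$. By Rellich's theorem, a subsequence converges almost everywhere, and the energy is lower semicontinuous \cite{KS}. For each $\gamma\in\pi_1Y$ and almost every $x$, both $u_j(x)$ and $u_j(\gamma x)=\sigma_j(\gamma)u_j(x)$ converge. Hence $\sigma_j(\gamma)$ is bounded, and (b) and (c) follow.
\end{proof}

\begin{lemma}\label{lem:start}
If the peripheral translation lengths of $\sigma_j$ tend to $0$, then there exist $X_j$, $u_j$ and $E$ as in Lemma \ref{lem:cpt}.
\end{lemma}
\begin{proof}
Triangulate a compact core of $\Sigma$ with one vertex on each boundary circle. Send each vertex to a point which the corresponding peripheral element moves by $o(1)$. Extend equivariantly by geodesic triangles, each of area less than $\pi$, and smooth the map. Give the core a Riemannian metric slightly larger than the pull-back. It has bounded area and boundary length $o(1)$.

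Attach half-infinite flat cylinders to obtain $X_j$. Extend the map over the first unit of height, constantly along the generators. The map is $1$-Lipschitz on a domain of bounded area, so its energy is bounded. The rest of each cylinder is cut off by an annulus whose modulus tends to infinity. By the Schwarz lemma it lies in a cusp neighbourhood of area $o(1)$.
\end{proof}

Let $K$ be a closed set of representations, invariant under conjugation and mapping classes. Denote by $\mathcal M(K,E)$ the set of points of moduli space which carry an equivariant map of energy at most $E$ for some member of $K$.

\begin{lemma}\label{lem:min}
If $\mathcal M(K,E)$ is non-empty and relatively compact, then some $\sigma\in K$ has an equivariant map of energy at most $E$ which is constant, holomorphic or antiholomorphic.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:cpt}, the energy attains its minimum over all triples $(X,\sigma,u)$ with $\sigma\in K$. The minimizer is harmonic, hence smooth. Compactly supported variations of $X$ show that its Hopf differential vanishes. A weakly conformal harmonic map between connected Riemann surfaces is of one of the three kinds.
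\end{proof}

\section{A maximum principle for branch points}\label{sec:max}

In this section we prove Theorem D, and we keep its hypotheses.

\subsection{Moving a branch point}\label{sec:surgery}
Near a branch point $x$ choose a coordinate with $f=z^m$, $m\ge2$, and put $\omega=e^{2\pi\sqrt{-1}/m}$. Let $I$ be a short smooth arc from $0$ along which $|z|$ increases. Cut the surface along $I\cup\omega I$. Then glue each side of $I$ to the opposite side of $\omega I$ by $z\mapsto\omega z$.

The cut opens a four-sided hole, and the gluing closes it along the other diagonal. So a disc is replaced by a disc. The map $f$ descends, and defines a new branched structure with the same holonomy and area. The two tips merge into a branch point.

At a puncture with $\beta_i>1$ we can do the same with two rays which bound a sector of angle $2\pi$. This lowers $\beta_i$ by one and creates a branch point. It is therefore enough to exclude branch points.

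\subsection{The resistance}
If $\Sigma$ has at least two punctures, let $Q=\{q_i\}$ be the set of punctures, and fix non-zero real numbers $a_i$ with sum zero. If it has a single puncture $q_1$, add a marked point $q_2\in X$ to the data, and put $Q=\{q_1,q_2\}$ and $(a_1,a_2)=(1,-1)$. Let $\mathcal B'$ be the set of these data which come from $\mathcal B$ and have a branch point outside $Q$. We must show that $\mathcal B'$ is empty.

There is a unique harmonic function $h$ on $X\setminus Q$ such that
\[
h=-a_i\log|\zeta_i|+h_i+o(1)\ \text{ at }q_i,\qquad h_1=0 .
\]
Define the \emph{resistance} by $R=\sum a_ih_i$.

Let $v$ be locally Lipschitz on $X\setminus Q$, and suppose that $v+a_i\log|\zeta_i|$ extends smoothly to $q_i$ with value $v_i$. Put
\[
J(v)=2\sum a_iv_i-\lim_{r\to0}\Big(\frac1{2\pi}\int_{X\setminus\bigcup\{|\zeta_i|<r\}}|\nabla v|^2+\sum a_i^2\log r\Big).
\]
Green's formula gives the Dirichlet principle
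\begin{equation}\label{eq:dirichlet}
J(v)=R-\frac1{2\pi}\int_X|\nabla(v-h)|^2 .
\end{equation}

\begin{lemma}\label{lem:proper}
$R$ is bounded above on $\mathcal B'$. Consider a sequence in $\mathcal B'$, with chosen branch points $x_j\notin Q$, along which $R$ is bounded below. Up to conjugation and mapping classes, a subsequence converges to a member of $\mathcal B'$ with a branch point $x\notin Q$. The values of $R$ and $h(x_j)$ converge to those of the limit.
\end{lemma}
\begin{proof}
Define $R_0$ like $R$, with $z_i$ in place of $\zeta_i$. It is a continuous function of $(X,Q)$, and
\[
R=R_0+\sum a_i^2\log m_i .
\]
In the one-puncture case, if $q_2$ approaches $q_1$ and $w=z_1(q_2)$, then
\[
R_0=\log|w|-\log\log(1/|w|)+O(1)\longrightarrow-\infty .
\]
By \eqref{eq:schwarz} and the compactness hypothesis, $R$ is bounded above. Moreover a lower bound for $R$ keeps $(X,Q)$ in a compact set and keeps each $m_i$ away from $0$.

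So we may assume that $(X_j,Q_j)$ converges. After normalizing by isometries, the maps $f_j$ converge to a holomorphic map $f$ by Montel's theorem, and the holonomies converge in $K$. The peripheral traces and \eqref{eq:GB} leave finitely many values for each $\beta_i$, so we may take these to be constant.

The functions $F_i$ of \eqref{eq:local} subconverge, and their limits do not vanish at $0$. Hence $f$ is non-constant and has the same $\beta_i$, and the natural coordinates converge. Also a fixed punctured neighbourhood of each $q_i$ contains no branch point of $f_j$. Thus $x_j$ subconverges to a branch point of $f$ outside $Q$. The area bound passes to the limit, and so do $h$ and $R$.
\end{proof}

\begin{proof}[Proof of Theorem D]
Suppose that $\mathcal B'$ is not empty. By Lemma \ref{lem:proper}, $R$ attains its maximum. Among the maximizers and their branch points $x\notin Q$, we can then choose one for which $h(x)$ is largest. In the coordinate of \S\ref{sec:surgery}, put
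\[
u(z)=h(\omega z)-h(z).
\]
This function is harmonic and vanishes at $0$.

Suppose that we perform the surgery along an arc $I$ on which $u=0$. Then $h$ descends to a locally Lipschitz function $h'$ on the new surface, and $J(h')=J(h)=R$. The new structure belongs to $\mathcal B'$, so its resistance is at most $R$. By \eqref{eq:dirichlet} it is again a maximizer, and $h'$ is its harmonic potential. There are two cases.

\medskip
\textbf{Case 1.} $u\not\equiv0$. The zero set of $u$ contains a smooth arc $I$ from $0$, and we use it for the surgery. Near an interior point of a seam, in the coordinate $z$, the function $h'$ equals $h(z)$ on one side and $h(\omega z)$ on the other. Since $h'$ is harmonic, unique continuation gives $u\equiv0$, a contradiction.

\medskip
\textbf{Case 2.} $u\equiv0$. Now every short segment $I$ is allowed. Since $h$ is harmonic and non-constant, we can choose $I$ so that $h$ is larger at its tip than at $x$. The tip becomes a branch point of a maximizer, which contradicts the choice of $x$.
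\end{proof}

\section{Representations with simple length spectrum bounded below}\label{sec:A}

\begin{defi}
A \emph{pinched sequence} on $\Sigma$ is a sequence of representations $\rho_j:\pi_1\Sigma\to G$ for which each end is of one of two kinds. At a \emph{puncture}, the holonomy lies in a fixed elliptic or parabolic conjugacy class. At a \emph{cuff}, it is hyperbolic and its length tends to $0$. The \emph{limit set} $K$ consists of all limits of subsequences, where each term may be conjugated and composed with a mapping class.
\end{defi}

The limit set is closed and invariant, and its peripheral traces are constant up to sign. The holonomy of an end may become trivial in the limit. The next lemma trades such an end for a cusp and a branch point.

We represent a non-elliptic $M\in G$ by the matrix $\left(\begin{smallmatrix}p&q\\ r&s\end{smallmatrix}\right)$ of trace at least $2$. Let $\xi_M$ be its traceless part, viewed also as the vector field
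\[
\xi_M(z)=\big(q+(p-s)z-rz^2\big)\,\partial_z
\]
on the oriented circle $\R\cup\{\infty\}$. Its zeros are the fixed points of $M$. A parabolic $M$ is positive exactly when $\xi_M\ge0$. We write $T_t$ for $z\mapsto z+t$.

\begin{lemma}\label{lem:convert}
Let $\Sigma$ have one end, with peripheral loop $a$. Let a pinched sequence $\rho_j$ converge to the holonomy $\sigma$ of a hyperbolic structure on the closed oriented surface obtained by filling the end. Suppose that $\rho_j(a)$ is hyperbolic or positive parabolic. Then some member of $K$ is the holonomy of a branched structure which has a branch point and has area $\Vol(\sigma)$.
\end{lemma}
\begin{proof}
Let $\Pi=\sigma(\pi_1\Sigma)$, a cocompact lattice. For $\gamma\in\Pi$, pushing the end along a loop gives an automorphism $\phi_\gamma$ of $\pi_1\Sigma$. It induces the identity on the closed surface group, and $\phi_\gamma(a)=\tilde\gamma a\tilde\gamma^{-1}$ with $\sigma(\tilde\gamma)=\gamma$. Let $\tau$ be near $\sigma$, and put $\xi=\xi_{\tau(a)}$. Replacing $\tau$ by $\tau\circ\phi_\gamma$ replaces $\xi$ by $\mathrm{Ad}(\tau(\tilde\gamma))\xi$. It moves $\tau$ by $O(\|\xi\|)$, because each generator is multiplied by conjugates of $a^{\pm1}$.

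Let $\nu$ be a non-elliptic vector field of norm one. If $\nu$ is positive somewhere, take a high power of a hyperbolic element of $\Pi$ whose repelling point lies in $\{\nu>0\}$. It sends $\nu$ to a field of norm greater than $2$ with positive mean over the circle. Call this an \emph{expanding move}. It is available whenever $\nu$ has non-negative mean. If $\nu$ is nowhere positive, it is parabolic. Since $\Pi$ is cocompact, some element then reduces its norm below $1/2$. Call this a \emph{contracting move}. By compactness, finitely many $\gamma$ provide these moves for all $\nu$ and for all $\tau$ in a neighbourhood $U$ of $\sigma$.

Fix a small $\eta>0$ and start from $\rho_j$. Apply contracting moves until an expanding move is available. This happens at once if $\rho_j(a)$ is positive parabolic. It happens after finitely many moves if $\rho_j(a)$ is hyperbolic, because $\|\xi\|$ is bounded below on a hyperbolic conjugacy class. Then apply expanding moves until $\|\xi\|\ge\eta$. Summing two geometric series, the total displacement is $O(\|\xi_{\rho_j(a)}\|+\eta)$, so the process stays in $U$.

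Letting $j\to\infty$ gives $\tau_\eta\in K$ within $O(\eta)$ of $\sigma$, with $\tau_\eta(a)$ positive parabolic. Now let $\eta\to0$. After conjugating by rotations and passing to a subsequence, we may assume that $\tau_\eta(a)=T_\varepsilon$ with $\varepsilon\to0^+$.

Let $f_0=w_0+z$ be the developing map of $\sigma$ on a small disc $|z|\le r<1$ about the filled point. On the punctured disc put
\[
f=w_0+z+\frac{\varepsilon}{2\pi\sqrt{-1}}\log z .
\]
This map takes values in $\HH$, has monodromy $T_\varepsilon$, and has one critical point, at $z=\sqrt{-1}\,\varepsilon/2\pi$. Near $|z|=r$ it is $C^1$-close to $f_0$. By a partition of unity it extends to a $\tau_\eta$-equivariant map which is $C^1$-close to $f_0$ on a fundamental domain for the rest of the surface. There it is an orientation-preserving local diffeomorphism. Pulling back the complex structure gives the branched structure, and \eqref{eq:GB} gives its area.
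\end{proof}

\begin{proposition}\label{prop:limit}
Let $K$ be the limit set of a pinched sequence on $\Sigma$. Suppose that $\mathcal M(K,E)$ is non-empty and relatively compact. Then, up to mirror image, some $\sigma\in K$ satisfies one of the following.
\begin{enumerate}[(a)]
\item $\sigma$ fixes a point of $\HH$.
\item $\sigma$ is the holonomy of a structure with no branch point, area at most $E$, and angles in $[0,2\pi]$.
\end{enumerate}
In case (b), if $\Sigma$ has only one end and its angle is $2\pi$, then that end is a negative parabolic puncture of the sequence.
\end{proposition}
\begin{proof}
Lemma \ref{lem:min} and Theorem D give (a) or (b). If the last assertion failed, Lemma \ref{lem:convert} would contradict Theorem D.
\end{proof}

\begin{proof}[Proof of Theorem A]
Take the constant sequence $\rho_j=\rho$. Its limit set $K$ is the orbit closure of $\rho$, and the lower bound for the lengths of curves holds throughout $K$. So the multicurve $\Delta$ of Lemma \ref{lem:cpt} is empty for every sequence in $K$. With Lemma \ref{lem:start}, this shows that $\mathcal M(K,E)$ is non-empty and relatively compact for large $E$.

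Let $\sigma$ be given by Proposition \ref{prop:limit}. Case (a) of that proposition contradicts the lower bound. Suppose that all the angles are less than $2\pi$. Then $\sigma$ has the same peripheral conjugacy classes as $\rho$. By Lemma \ref{lem:open}, a point of the orbit of $\rho$ is the holonomy of a cone surface, and hence so is $\rho$.

Suppose that some angle is $2\pi$, so that $\sigma$ is trivial at that puncture. If $n\ge2$, a curve enclosing it and one other puncture has length zero under $\sigma$, which is impossible. So $n=1$, and the last assertion of Proposition \ref{prop:limit} gives alternative (b) of the theorem.
\end{proof}

\section{Short curves of a totally hyperbolic representation}\label{sec:short}

In this section $\rho$ satisfies the hypotheses of Theorem B. We also assume that neither $\rho$ nor $\bar\rho$ has
\begin{equation}\label{eq:exc}
n=1,\qquad\theta_1=2\pi,\qquad\Vol=2\pi(2g-2),
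\end{equation}
since Theorem B is clear in that case.

\subsection{Elementary pieces}
Let $\Gamma_j$ be multicurves on $S$ whose lengths tend to $0$. After passing to a subsequence, the restrictions of $\rho$ to the components of $S\setminus\Gamma_j$ form pinched sequences, which we call \emph{pieces}. From now on we pass to subsequences, conjugate, and change markings without comment. We usually drop the index $j$, and all assertions are meant for large $j$.

For a pair of pants with ends $a,b,c$, let $A,B$ be the holonomies of counterclockwise loops about $a,b$, chosen so that $C=AB$ corresponds to the clockwise loop about $c$. Thus $C$ is the peripheral element of the piece on the other side of $c$. For non-elliptic $A$ and $B$, put
\[
\langle A,B\rangle=\tr(\xi_A\xi_B)=\tr(AB)-\tfrac12\tr A\tr B .
\]

\begin{defi}
A piece is \emph{elementary} if it is of one of the following types.
\begin{itemize}
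\item A \emph{positive geometric} piece converges to the holonomy of a cone surface. A \emph{negative geometric} piece is the mirror image of a positive one. The \emph{area} of the piece is the area of that cone surface.
\item A \emph{null} piece is a pair of pants with no elliptic end, such that $\tr A$, $\tr B$ and $\tr(AB)$ tend to $2$.
\item A \emph{rotation} piece is a pair of pants with two elliptic punctures and one cuff, which converges to a representation trivial on the cuff.
\end{itemize}
A \emph{decomposition} is a sequence of multicurves, with lengths tending to $0$, all of whose pieces are elementary. Its area is the total area of its geometric pieces.
\end{defi}

A positive geometric piece has $k=0$ and $\Vol>0$, and it has no negative parabolic puncture. A rotation piece has volume zero, and its two angles add up to $2\pi$. So it and its mirror image have $k=0$.

A null piece has volume zero. Indeed, the product of the lifts of $A$ and $B$ which have fixed points has translation number in $[-2\pi,2\pi]$, and this number lies in $4\pi\mathbb Z$ because $\tr(AB)\ge2$. So the defect of a null piece is $1$ minus the number of its negative parabolic punctures.

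\begin{proposition}\label{prop:dec}
Every piece $\Sigma$ has a decomposition. If its limit set $K$ has $\mathcal M(K,E)\ne\emptyset$, then it has a decomposition of area at most $E$.
\end{proposition}
\begin{proof}
By Lemmas \ref{lem:start} and \ref{lem:cpt}, the first assertion follows from the second. We prove the second by induction on the dimension of the moduli space of $\Sigma$.

Suppose that $\mathcal M(K,E)$ is not relatively compact. Apply Lemma \ref{lem:cpt} to a sequence $\sigma_m\in K$ whose Riemann surfaces leave every compact set. Approximate each $\sigma_m$ by a term of the pinched sequence, so closely that conclusions (a) and (b) of that lemma persist. Then $\Delta$ cuts $\Sigma$ into simpler pieces of total energy at most $E$, and the induction hypothesis applies.

Otherwise take $\sigma$ from Proposition \ref{prop:limit}. It is a limit of totally hyperbolic representations, so it sends no curve to an elliptic element. If $\sigma$ fixes a point of $\HH$, it is therefore trivial on all curves. Any pants decomposition then consists of null and rotation pieces. In case (b) with all angles less than $2\pi$, the piece $\Sigma$ is geometric.

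It remains to consider an end $a$ of angle $2\pi$. There is another end $b$, since \eqref{eq:exc} is excluded. By \eqref{eq:GB}, $\Sigma$ is not a pair of pants. A curve enclosing $a$ and $b$ has limit holonomy $\sigma(b)$, which must therefore be parabolic or trivial. This curve cuts off a null piece. The remaining piece is simpler, and its limit carries the same structure with $a$ filled in. Apply the induction hypothesis to it.
\end{proof}

\subsection{Null pieces}
Let $P$ be a null piece and let $c$ be a cuff of $P$. We can conjugate so that
\begin{equation}\label{eq:mat}
C=\begin{pmatrix}\lambda&0\\0&\lambda^{-1}\end{pmatrix},\quad
A=\begin{pmatrix}p&q\\ r&s\end{pmatrix},\quad
B=\begin{pmatrix}s\lambda&-q/\lambda\\-r\lambda&p/\lambda\end{pmatrix},
\end{equation}
with $\lambda>1$. Then $\{\xi_C>0\}=(0,\infty)$. The hypothesis on pairs of pants gives $qr\ne0$. With $l=\lambda-\lambda^{-1}$ we have
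\begin{equation}\label{eq:tr}
\tr B-\tfrac12\tr A\tr C=\tfrac l2(s-p),\qquad
\tr A-\tfrac12\tr B\tr C=\tfrac l2(p/\lambda-s\lambda).
\end{equation}

\begin{lemma}\label{lem:alg}
\begin{enumerate}[(a)]
\item If $c$ is an end of greatest length, then $s\le p\le\lambda^2s$, and each of the two intervals between the fixed points of $C$ contains a fixed point of $A$ or of $B$.
\item If $\xi_A<0$ on $\{\xi_C>0\}$, then $b$ is strictly longer than $a$ and $c$, and $\xi_B<0$ at the fixed points of $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Both left-hand sides in \eqref{eq:tr} are at most $0$, which gives the inequalities. The zeros of $\xi_A$ are real, with product $-q/r$ and sum $(p-s)/r$. Those of $\xi_B$ are real, with product $-q/(r\lambda^2)$ and sum $(p/\lambda-s\lambda)/(r\lambda)$. If $qr>0$, the zeros of $\xi_A$ have opposite signs. If $qr<0$, the two sums are non-zero and have opposite signs. The claim follows in both cases.

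(b) Here $r>0$ and both zeros of $\xi_A$ are negative, so $p<s$. By \eqref{eq:tr}, $\tr B>\tr C$. Also $\tr B-\tr A=(\lambda-1)(s-p/\lambda)>0$. At a zero $z$ of $\xi_A$ one computes $\xi_B(z)=lz(rz+s)$. This is negative, because $z<0$ and $rz+s$ is an eigenvalue of $A$.
\end{proof}

\begin{lemma}[Twist]\label{lem:twist}
Let $\Sigma\ne P$ be a piece adjacent to the null piece $P$ along $c$. Suppose that $\Sigma$ converges to a representation $\sigma$ with $\Vol(\sigma)\ne0$ and with $\sigma(c)$ parabolic. Let $I$ be the open interval on which $\xi_C$ has the sign of $\sigma(c)$, and put $\varphi=\xi_A/\xi_C$ on $I$. Suppose that $\varphi(z_j)\to t\in\R$ for some $z_j\in I$.
\begin{enumerate}[(a)]
\item If $\sigma(c)=T_1$, then after Dehn twists about $c$ the points $z_j$ are bounded, $A\to T_t$ and $B\to T_{1-t}$.
\item If $t=0$, then for large $j$ the function $\varphi$ tends to $-\infty$ at both endpoints of $I$.
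\end{enumerate}
\end{lemma}
\begin{proof}
Up to conjugation and mirror image, we may assume that $\sigma(c)=T_1$ in both parts.

(a) A Dehn twist conjugates $A$ and $B$ by $C$ and leaves the representation of $\Sigma$ unchanged. So we can arrange that $z_j\in[0,2]$. The field $\eta=\xi_A-\varphi(z_j)\xi_C$ vanishes at $z_j$, and we write
\[
\eta=\big(\kappa(z-z_j)+\mu(z-z_j)^2\big)\partial_z .
\]
Since $P$ is null, $\langle A,A\rangle$, $\langle A,C\rangle$ and $\langle C,C\rangle$ tend to $0$. Hence $\kappa^2/2=\tr\eta^2\to0$. Likewise $\tr(\eta\xi_C)=-\mu(1+o(1))+o(1)$ tends to $0$. Thus $\eta\to0$, which proves (a).

(b) The element $A$ does not fix the endpoints of $I$, so $|\varphi|$ tends to infinity there. If the claim fails, then along a subsequence $\varphi$ takes any prescribed value $t\in(0,1)$, and we apply (a) to this $t$.

The group $\pi_1\Sigma$ is generated by simple loops based on $c$, and $\sigma$ does not fix $\infty$ because $\Vol(\sigma)\ne0$. Choose such a loop $\gamma$ for which the lower left entry $e$ of $\sigma(\gamma)$ is non-zero. Join $a$ to $b$ by a simple arc which follows $\gamma$ in $\Sigma$, and consider the curve enclosing $a$, $b$ and this arc. In the limit $\pi_1P$ acts by translations. So the trace of the curve tends to
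\[
\tr\big(T_t\,\sigma(\gamma)\,T_{1-t}\,\sigma(\gamma)^{-1}\big)=2-t(1-t)e^2 .
\]
For small $t$ the curve is elliptic, a contradiction.
\end{proof}

\begin{lemma}\label{lem:adj}
In a decomposition of $S$, let $c$ be an end of greatest length of a null piece $P$. Then $c$ is a cuff, and the piece on its other side is geometric.
\end{lemma}
\begin{proof}
Since $P\ne S$, some end is a cuff, and cuffs have positive length. So $c$ is a cuff. Use \eqref{eq:mat}, with $|q|=|r|$. By Lemma \ref{lem:alg}(a), $p-s=O(l)$. Also $4qr=(\tr A)^2-4-(p-s)^2=O(l^2)$. In particular $A$ tends to the identity. We exclude three cases.

\medskip
\textbf{Case A.} The other side is $P$ itself. The gluing gives a one-holed torus whose commutator trace is at least $2$ and tends to $2$. It is not equal to $2$, since otherwise $\rho(\pi_1P)$ would fix a point of $\partial\HH$. But a representation of the one-holed torus with commutator trace in $(2,18]$ sends some non-separating curve to a non-hyperbolic element (Goldman \cite{Go1}; see also \cite[\S2.3]{MW}). This is a contradiction.

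\medskip
In the other two cases, the other side is a different pair of pants. Write its relation as $C=A'B'$, with $A',B'$ as in \eqref{eq:mat} with primed entries. Put $A_m=C^mAC^{-m}$. The elements $A_mA'^{-1}$ and $A_mB'^{-1}$ represent curves in the four-holed sphere formed by the two pairs of pants. Their traces are
\begin{align*}
y_m&=ps'+sp'-qr'\lambda^{2m}-rq'\lambda^{-2m},\\
y'_m&=pp'/\lambda+ss'\lambda+qr'\lambda^{2m+1}+rq'\lambda^{-2m-1}.
\end{align*}

\textbf{Case B.} The other side is null. By \eqref{eq:tr}, both $p'-s'$ and $p'/\lambda-s'\lambda$ are $o(1/l)$, and so $q'r'=o(1/l^2)$. It follows that $ps'+sp'\to2$, that $pp'/\lambda+ss'\lambda\to2$, and that $(qr')(rq')\to0$. Since $qr'\ne0$ and $\lambda\to1$, we can choose $m$ so that $|qr'|\lambda^{2m}\to1$. Then one of $y_m,y'_m$ tends to $1$, and we have an elliptic curve.

\medskip
\textbf{Case C.} The other side is a rotation piece. Then $\tr A'=\tr B'$, which gives $p'=\lambda s'$. Hence $p'$, $s'$ and $q'r'$ are bounded, and $q'r'\neq0$ because $A'$ is elliptic. So $C^{-m}A'C^m$ is bounded for a suitable $m$. Since $A$ tends to the identity, $y_m\to\tr A'\in(-2,2)$. Again we have an elliptic curve.
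\end{proof}

The next proposition is the main step. In its proof we carry one end of a null piece through the surface, toward the axis of that end.

\begin{proposition}\label{prop:null}
In the situation of Lemma \ref{lem:adj}, let $\Sigma$ be the geometric piece across $c$, and let $I$ be as in Lemma \ref{lem:twist}. Then one of the other ends of $P$, say $a$, is a parabolic puncture whose fixed point lies in $I$. Its sign is opposite to the sign of $\Sigma$.
\end{proposition}
\begin{proof}
We may assume that $\Sigma$ is positive. By Lemma \ref{lem:alg}(a), we can name the ends so that $A$ has a fixed point in $I=\{\xi_C>0\}$. If $a$ is a puncture, it is negative by Lemma \ref{lem:twist}(b). So we suppose that $a$ is a cuff, and derive a contradiction.

\medskip
\textbf{Step 1: an extremal choice.} Call a tuple $(\Gamma,P,a,b,c)$ \emph{admissible} if the following hold.
\begin{itemize}
\item $\Gamma$ is a multicurve, and $P$ is a component of $S\setminus\Gamma$ which is a pair of pants with non-elliptic ends $a,b,c$. The ends $a$ and $c$ lie on $\Gamma$.
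\item The component $\Sigma$ across $c$ is not $P$. It has $k=0$ and $\Vol>0$, and it has no negative parabolic puncture.
\item $A$ has a fixed point in $\{\xi_C>0\}$.
\end{itemize}
The \emph{weight} of the tuple is $|\langle A,B\rangle|+\ell_\rho(a)$. A sequence of admissible tuples is \emph{bad} if the weights tend to $0$ and the lengths of the curves of $\Gamma\setminus c$ tend to $0$. In that case $P$ is null, and the length of $c$ tends to $0$ as well.

By assumption a bad sequence exists. Choose one for which the number $N$ of curves in $\Gamma$ is as large as possible. Let $\delta_j$ be the greatest length in $\Gamma_j\setminus c_j$. Let $\mathcal C_j$ be the set of admissible tuples with $N$ curves, with $\ell_\rho(a)=\ell_\rho(a_j)$, and with all lengths in $\Gamma\setminus c$ at most $\delta_j$. The weight on $\mathcal C_j$ is at least $\ell_\rho(a_j)>0$. So, without increasing the weight, we can replace the $j$-th tuple by one whose weight is less than twice the infimum on $\mathcal C_j$. The new sequence is still bad.

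We claim that all its pieces are elementary. Refine $\Gamma$ to a decomposition by Proposition \ref{prop:dec}. The new pieces inside $\Sigma$ have no negative parabolic puncture. So the null ones have defect $1$. By \eqref{eq:kk}, a negative geometric one of genus $g'$, with $p$ punctures and $m\ge1$ cuffs, has defect $4g'-4+p+2m$. This is non-negative, and positive if $m\ge2$. The remaining pieces have defect $0$. As $k(\Sigma)=0$, all these defects vanish.

If $\Sigma$ was really subdivided, the new piece across $c$ has at least two cuffs. It is therefore positive geometric. Hence the refined sequence is bad in every case. By the maximality of $N$ no curve was added, which proves the claim. In particular $\Sigma$ is positive geometric.

\medskip
\textbf{Step 2: moving the end $a$.} Apply Lemma \ref{lem:twist}(a) at the fixed point $z_j$ of $A$. On $\Sigma'=\Sigma\cup_cP$ the representations then converge, with $A\to1$ and $B\to T_1$. The surface $\Sigma$ has no elliptic puncture, because a curve enclosing $a$ and such a puncture would be elliptic. So the limit group $\Pi$ is a lattice with cusps. Let
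\[
\nu=\lim\xi_A/\|\xi_A\| .
\]
This non-zero field vanishes at $z_\infty=\lim z_j\in\R$.

Let $D_0\in\Pi$ be a conjugate of the holonomy of a counterclockwise loop about a cusp. By pushing the end $a$, we find a pair of pants $P'\subset\Sigma'$ with ends $a,d,d'$ and relation $D'=AD$, such that $d$ is an end of $\Sigma'$ and $D,D'\to D_0$. The piece $P'$ is null. The piece $\Sigma''=\Sigma'\setminus P'$ is positive geometric, with limit group $\Pi$. Thus $\Gamma'=(\Gamma\setminus c)\cup d'$ is again a decomposition.

Put $I'=\{\xi_{D'}>0\}$, and fix a point $z_0$ of the circle which is not fixed by $D_0$. The ratio $\xi_A/\xi_{D'}$ tends to $0$ at $z_0$. By Lemma \ref{lem:twist}(b), $\xi_A<0$ at the endpoints of $I'$. These endpoints converge to the fixed point of $D_0$. Such fixed points are dense in the circle, so $\nu\le0$ everywhere. Therefore $\nu$ is a negative multiple of $(z-z_\infty)^2\partial_z$. It follows that
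\[
\ell_\rho(a)=o(\|\xi_A\|),\qquad \langle A,B\rangle/\|\xi_A\|\to\tr(\nu\xi_{T_1})\ne0 .
\]

We now choose $D_0$ so that
\[
|\tr(\nu\xi_{D_0})|<\tfrac13|\tr(\nu\xi_{T_1})| .
\]
If $z_\infty$ is a cusp of $\Pi$, take $D_0$ fixing it. Otherwise $z_\infty$ is a conical limit point. Then the $\Pi$-orbit of $\nu$ accumulates at $0$, and a conjugate of $T_1$ will do. For this choice,
\begin{equation}\label{eq:half}
\max\big(|\langle A,D\rangle|,|\langle A,D'\rangle|\big)+\ell_\rho(a)<\tfrac12\big(|\langle A,B\rangle|+\ell_\rho(a)\big).
\end{equation}

\textbf{Step 3: the contradiction.} Suppose that $A$ has a fixed point in $I'$. Then $(\Gamma',P',a,d,d')$ belongs to $\mathcal C_j$. By \eqref{eq:half} its weight is less than the infimum, which is absurd.

Hence $\xi_A<0$ on $I'$. By Lemma \ref{lem:alg}(b), $d$ is the longest end of $P'$, and the fixed points of $A$ lie in $\{\xi_D<0\}$. By Lemma \ref{lem:adj}, $d$ is a cuff and the piece $\Sigma^*$ across it is geometric. Its peripheral element at $d$ is $D^{-1}$.

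If $\Sigma^*$ is positive, then $(\Gamma',P',a,d',d)$ is admissible. It lies in $\mathcal C_j$, since $\ell_\rho(d')<\ell_\rho(d)\le\delta_j$. Its weight is $|\langle A,D'\rangle|+\ell_\rho(a)$, and \eqref{eq:half} gives the same contradiction.

If $\Sigma^*$ is negative, apply Lemma \ref{lem:twist} to $P'$ and $\Sigma^*$. The interval of that lemma is $\{\xi_D>0\}$. It contains $z_0$, and $A$ has no fixed point in its closure, so $\xi_A<0$ on that closure. The ratio $\xi_A/\xi_{D^{-1}}$ then tends to $+\infty$ at the endpoints, while its value at $z_0$ tends to $0$. This contradicts Lemma \ref{lem:twist}(b).
\end{proof}

\section{Bowditch's question and the mapping class group}\label{sec:B}

\subsection{Extremality}
\begin{proof}[Proof of Theorem B]
We keep the assumptions of Section \ref{sec:short}. By Proposition \ref{prop:dec}, $S$ has a decomposition. By \eqref{eq:GB}, the area of a decomposition takes only finitely many values. Choose a decomposition of least area.

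Attach each null piece to the geometric piece across one of its longest ends. A geometric piece, together with the null pieces attached to it, will be called a \emph{block}, and it has the sign of the geometric piece. By Proposition \ref{prop:null} and Lemma \ref{lem:twist}(a), each block converges after Dehn twists. In the limit, the distinguished puncture $a$ of each null piece becomes trivial, and its end $b$ becomes a parabolic with the sign of the block. Thus a positive block has $k=0$ and $\Vol>0$, and all its cuffs converge to positive parabolics.

We claim that all blocks have the same sign. A rotation piece has only one cuff, so removing the rotation pieces does not disconnect $S$. If the claim fails, a positive block $\Sigma_+$ is therefore adjacent to a negative block $\Sigma_-$ along some curve $d$. Let $D$ be the peripheral element of $\Sigma_+$ at $d$.

\medskip
\textbf{Case A.} One of the two blocks contains a null piece. Up to mirror image it is $\Sigma_+$. Then $\Sigma_+$ has a negative parabolic puncture $a$ with $A\to1$. A pair of pants in $\Sigma_+$ which has $a$ and $d$ among its ends is null. Apply Lemma \ref{lem:twist} to this pair of pants and $\Sigma_-$. The interval is $\{\xi_D>0\}$. The ratio $\xi_A/\xi_{D^{-1}}$ is non-negative on it, and tends to $0$ at any point not fixed by $\lim D$. This contradicts Lemma \ref{lem:twist}(b).

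\medskip
\textbf{Case B.} Both blocks are geometric pieces. Conjugate their representations separately so that they converge. Since the signs are opposite, we can arrange that $D\to T_1$ in both normalizations.

Near $T_1$, two elements with the same trace are conjugate by an element near the identity. So we may assume that the two normalizations differ by an element $D^t$ of the centralizer of $D$. After Dehn twists about $d$, we have $t\in[0,1]$. Hence the piece $\Sigma_+\cup_d\Sigma_-$ converges.

The limit restricts to the holonomies of two cone surfaces of opposite orientations. Their cusps at $d$ develop onto horoballs centred at $\infty$. For large $y$, delete from both cusps the part which develops above the horocycle $\operatorname{Im}z=y$. Glue the two boundary circles by means of the developing maps.

The result is a Riemann surface of finite type, with an equivariant map which is a local isometry away from the seam. The energy of this map is its area, which is strictly less than the sum of the areas of $\Sigma_+$ and $\Sigma_-$. By Proposition \ref{prop:dec}, the piece $\Sigma_+\cup_d\Sigma_-$ has a decomposition of smaller area. This contradicts our choice, and the claim is proved.

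\medskip
After passing to $\bar\rho$ if necessary, all blocks are positive. Rotation pieces have defect and volume zero. Additivity now gives $k(\rho)=0$ and $\Vol(\rho)\ge0$.

Finally, suppose that no $\theta_i$ and no $\theta_i+\theta_j$ equals $2\pi$. Then there are no null pieces and no rotation pieces. By Lemma \ref{lem:open}, for large $j$ every piece is the holonomy of a positively oriented cone surface with geodesic boundary. Adjacent pieces develop on opposite sides of their common axis. So they glue to a cone surface with holonomy $\rho$.
\end{proof}

\subsection{Almost every representation}
\begin{proof}[Proof of Theorem C]
Lift the representations to $\mathrm{SL}(2,\R)$. There are finitely many choices for the signs of the peripheral traces. For each choice, the variety $V$ of $\mathrm{SL}(2,\mathbb C)$-characters with these traces is irreducible of dimension $6g-6+2n$ \cite{Wh}. This is also the real dimension of $\mathcal X$. Hence a non-zero regular function on $V$ vanishes only on a null subset of $\mathcal X$.

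By gluing representations of pairs of pants, the traces of the curves of a pants decomposition can be given generic complex values on $V$. So the trace of a curve is non-constant on $V$. A pair of pants with boundary traces $x,y,z$ is reducible exactly when $x^2+y^2+z^2-xyz=4$. This is not an identity on $V$, unless $S$ is a once-punctured torus with commutator trace $2$. In that case $V$ contains no irreducible character.

There are countably many curves and pairs of pants. So for almost every point of $\mathcal X$, every pair of pants is irreducible, and every curve is either hyperbolic or elliptic of infinite order. If no curve is elliptic, Theorem B applies. This proves the first assertion of (a). It also proves (b), because when $\Vol(\rho)>0$ the conclusion of Theorem B must hold for $\rho$ rather than $\bar\rho$.

If $\rho(\alpha)$ is elliptic, then $\rho(\alpha)^{m_j}\to1$ for some $m_j\to\infty$. The corresponding powers of the Dehn twist about $\alpha$ carry $[\rho]$ to a sequence converging to $[\rho]$. Every non-empty open set of non-extremal points contains such a point, and the second assertion of (a) follows.
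\end{proof}

\begin{thebibliography}{TWZ}

\bibitem[Bo]{Bo} B. H. Bowditch, \emph{Markoff triples and quasifuchsian groups}, Proc. London Math. Soc. 77 (1998), 697--736.

\bibitem[BIW]{BIW} M. Burger, A. Iozzi and A. Wienhard, \emph{Surface group representations with maximal Toledo invariant}, Ann. of Math. 172 (2010), 517--566.

\bibitem[CEG]{CEG} R. Canary, D. Epstein and P. Green, \emph{Notes on notes of Thurston}, London Math. Soc. Lecture Note Ser. 111 (1987), 3--92.

\bibitem[DT1]{DT1} B. Deroin and N. Tholozan, \emph{Supra-maximal representations from fundamental groups of punctured spheres to $\mathrm{PSL}(2,\R)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019), 1305--1329.

\bibitem[DT2]{DT2} B. Deroin and N. Tholozan, \emph{Holonomies of hyperbolic surfaces with one branch point}, arXiv:2610.42079.

\bibitem[Ga]{Ga} D. Gabai, \emph{The simple loop conjecture}, J. Differential Geom. 21 (1985), 143--149.

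\bibitem[Go1]{Go1} W. Goldman, \emph{The modular group action on real $SL(2)$-characters of a one-holed torus}, Geom. Topol. 7 (2003), 443--486.

\bibitem[Go2]{Go2} W. Goldman, \emph{Mapping class group dynamics on surface group representations}, Proc. Sympos. Pure Math. 74 (2006), 189--214.

\bibitem[JR]{JR} V. Joshi and I. Ryu, \emph{From Bowditch's question to Goldman's conjecture for type-preserving representations}, arXiv:2609.02065.

\bibitem[KS]{KS} N. Korevaar and R. Schoen, \emph{Sobolev spaces and harmonic maps for metric space targets}, Comm. Anal. Geom. 1 (1993), 561--659.

\bibitem[Li]{Li} Y. Lin, \emph{Goldman's ergodicity conjecture and branched developing maps}, arXiv:2611.20374.

\bibitem[MW]{MW} J. March\'e and M. Wolff, \emph{The modular action on $\mathrm{PSL}_2(\R)$-characters in genus 2}, Duke Math. J. 165 (2016), 371--412.

\bibitem[MY]{MY} W. Meeks and S.-T. Yau, \emph{The classical Plateau problem and the topology of three-dimensional manifolds}, Topology 21 (1982), 409--442.

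\bibitem[Na]{Na} A. K. Nair, \emph{On dynamics of the mapping class group action on relative $\mathrm{PSL}(2,\R)$-character varieties}, arXiv:2502.09513.

\bibitem[Pa]{Pa} H. Pan, \emph{On finite marked length spectral rigidity of hyperbolic cone surfaces and the Thurston metric}, arXiv:1703.01779.

\bibitem[Ry]{Ry} I. Ryu, \emph{On totally hyperbolic non-Fuchsian type-preserving representations}, arXiv:2511.13989.

\bibitem[SU]{SU} J. Sacks and K. Uhlenbeck, \emph{Minimal immersions of closed Riemann surfaces}, Trans. Amer. Math. Soc. 271 (1982), 639--652.

\bibitem[SY]{SY} R. Schoen and S.-T. Yau, \emph{Existence of incompressible minimal surfaces and the topology of three dimensional manifolds with non-negative scalar curvature}, Ann. of Math. 110 (1979), 127--142.

\bibitem[Ta]{Ta} S. P. Tan, \emph{Branched $\mathbb{C}P^1$-structures on surfaces with prescribed real holonomy}, Math. Ann. 300 (1994), 649--667.

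\bibitem[TWZ]{TWZ} S. P. Tan, Y. L. Wong and Y. Zhang, \emph{Generalizations of McShane's identity to hyperbolic cone-surfaces}, J. Differential Geom. 72 (2006), 73--112.

\bibitem[Wa]{Wa} X. Wan, \emph{Ergodicity of the mapping class group action on components with small nonzero Euler number}, arXiv:2611.34353.

\bibitem[Wh]{Wh} J. P. Whang, \emph{Global geometry on moduli of local systems for surfaces with boundary}, Compos. Math. 156 (2020), 1517--1559.

\bibitem[Ya]{Ya} T. Yang, \emph{On type-preserving representations of the four-punctured sphere group}, Geom. Topol. 20 (2016), 1213--1255.

\end{thebibliography}

\end{document}
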